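# Fast Near-Optimal Length-Constrained Expander Decompositions of Directed Graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

An $(h,s)$-length $\phi$-expander decomposition lengthens edges so that nodes which remain within distance $h$ can exchange flow along paths of length $hs$ with congestion about $1/\phi$. Undirected graphs have such decompositions of size $sn^{O(1/s)}\cdot\phi m$. The known close-to-linear time algorithm needs $s=\exp(\mathrm{poly}(1/\epsilon))$ to reach size $n^{\epsilon}\cdot\phi m$. It also takes time polynomial in $h$ and applies only to undirected graphs.

We give a randomized algorithm that computes a decomposition of size $n^{O(\log s/s)+o(1)}\cdot\phi m$ in time $m^{1+O(\log s/s)+o(1)}$, for every $h$, in both undirected and directed graphs. For constant $s$, the exponent of the size is optimal up to the factor $\log s$. As an application, we approximate within a constant factor, in close-to-linear time, the minimum congestion of multi-commodity flow with symmetric demands in directed graphs.

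## 1 Introduction

Length-constrained expander decompositions, introduced in [HRG22], let an algorithm control the congestion and the length of flow paths at once. In undirected graphs they underlie:

- constant approximations for multi-commodity flow in close-to-linear time, that is, with exponent $1+\epsilon$ for any constant $\epsilon>0$ [HHL+24];
- fully dynamic constant-approximate distance oracles with $n^\epsilon$ worst-case update time [HLS24];
- constant-approximate distance labels that tolerate many edge failures [HLRS26].

Informally, a graph is an **$(h,s)$-length $\phi$-expander** if every degree-bounded demand between nodes at distance at most $h$ can be routed along paths of length $hs$ with congestion about $1/\phi$. In a directed graph, the two nodes must be close in both directions. An **$(h,s)$-length $\phi$-expander decomposition** is a length increase that turns the graph into such an expander. Its quality is measured by the **length slack** $s$ and by the **cut slack**, which is its size divided by $\phi m$. Formal definitions are in Section 2.

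The best possible tradeoff is essentially known. Bodwin, Haeupler, Hershkowitz and Tan [BHHT25] prove that cut slack $sn^{O(1/s)}$ is achievable in undirected graphs, and high-girth graphs require $n^{\Omega(1/s)}/s$ (Section 2.2). As they point out, fast algorithms are exponentially far from this. The algorithm of [HHT24] has cut slack $n^\epsilon$, length slack $\exp(\mathrm{poly}(1/\epsilon))$ and running time $\tilde O(m\cdot n^{\mathrm{poly}(\epsilon)}\mathrm{poly}(h))$.

Less is known for directed graphs. Haeupler, Long, Saranurak and Wang [HLSW25] prove existence, note that their proof gives a polynomial-time algorithm, and leave fast constructions to future work. Haeupler, Jiang and Saranurak [HJS26] construct a weak variant within a min-cost flow algorithm for dense graphs.

### 1.1 Our Contributions

We close the exponential gap up to a logarithmic factor, and we do so for directed graphs as well.

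**Theorem 1.1 (Fast Decompositions, Simplified).** *Let $s$ be at least a sufficiently large constant. Given $h,\phi>0$ and a simple directed or undirected graph with edge lengths, one can compute with high probability an $(h,s)$-length $\phi$-expander decomposition with cut slack $n^{O(\log s/s)+o(1)}$ in time $m^{1+O(\log s/s)+o(1)}$.*

Thus cut slack $n^\epsilon$ and time $m^{1+\epsilon}$ require only $s=O(\epsilon^{-1}\log\epsilon^{-1})$, and $s=\Omega(\epsilon^{-1})$ is necessary regardless of running time. The decomposition is *strong*: routing paths are short after the length increase is applied. Theorem 5.3 gives the version with capacities and node-weightings.

Our second result concerns *symmetric demands*, where each pair must send the same amount in both directions.

**Theorem 1.2 (Directed Multi-Commodity Flow).** *Fix $\epsilon\in(0,1/2)$. Given an $m$-edge directed graph and $q$ symmetric demands, with polynomially bounded integer capacities and demands, one can approximate the minimum congestion within a factor $O(\epsilon^{-2}\log\epsilon^{-1})$ with high probability in time $O((m+q)^{1+\epsilon})$.*

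We know of no earlier constant approximation for this problem in close-to-linear time. For comparison, the approximation scheme of [Mad10] takes time $\tilde O((m+q)n)$.

We now sketch the proof of Theorem 1.1. The algorithm of [HHT24] certifies expansion by embedding an explicit graph produced by a cut-matching game [HHG25]. We never write a routing down. Instead, we make every node the root of a tree. We repeatedly keep a random $1/g$ fraction of the trees and use a single-commodity flow to give each surviving leaf $g$ children. One tree is left at the end, and it is badly congested. However, a link with $x$ leaves below it is in the final tree with probability about $1/x$, *however the flows were chosen*. The distribution of the final tree is therefore a low-congestion routing. If growth stalls, flow duality supplies a cheap length increase, after which small sets can be split off and handled recursively.

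These length increases damage routings that we certified earlier. We therefore work in epochs with growing capacities, and we reattach damaged nodes to undamaged ones. Each epoch adds only $2h$ to the routing lengths, so the length slack does not compound.

Several ingredients come from earlier work. Subsampling and growing clusters is the idea of the Baswana–Sen spanner [BS07]. Lemma 3.3 adapts the sampling filter of [CLRS20] and the region growing of [Sey95]. Epochs with changing sparsity appear in [HHT24], and reattachment resembles trimming [SW19]. Exponential edge prices come from [AAF+97, GK07], and boosting a length-constrained routing with them follows [HHL+24].

We do not remove the factor $\log s$. Unlike that of [HHT24], our algorithm is sequential and does not output explicit routing paths. Accordingly, Theorem 1.2 computes a value rather than a flow.

## 2 Preliminaries

### 2.1 Graphs and Flows

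Edges have lengths $\ell_e\ge0$ and capacities in $(0,\infty]$, with $\infty\cdot0=0$. An edge is *free* if it has length $0$ and infinite capacity. The *load* of a flow on an edge is the amount crossing it. A demand is *unit* if each node sends at most $1$ and receives at most $1$. "With high probability" (w.h.p.) means with probability $1-n^{-c}$ for any desired constant $c$.

**Theorem 2.1 ([BCK+23, BNW22]).** *A min-cost flow instance with $m'\le\mathrm{poly}(n)$ edges and integer data bounded by $\mathrm{poly}(n)$ can be solved w.h.p. in time $m'n^{o(1)}$, with integral optimal primal and dual solutions.*

The dual solution comes from shortest paths in the residual graph. We decompose acyclic integral flows into unit paths implicitly. For a flow of value $F$, dynamic trees [ST83] give the endpoints of these paths, and their lengths under any length function, in time $\tilde O(m'+F)$.

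### 2.2 Background on Length-Constrained Expander Decompositions

We follow [BHHT25] and, for directed graphs, [HLSW25]. Let $G$ have capacities $U$. A *node-weighting* is a function $A:V\to\mathbb R_{\ge0}$, by default the degree. Its sum is $|A|$. A demand $D$ is *$A$-respecting* if each $v$ sends at most $A(v)$ and receives at most $A(v)$. It is *$h$-length* if $D(v,v')>0$ implies $d(v,v')\le h$ and $d(v',v)\le h$. This includes all symmetric $h$-length demands.

A *cut* $C:E\to\mathbb R_{\ge0}$ has size $|C|=\sum_eU_eC(e)$. The graph $G-C_{hs}$ has lengths $\ell+hsC$.

**Definition 2.2.** A cut $C$ is *$(h,s)$-length $\phi$-sparse* if some nonzero $A$-respecting $h$-length demand $D$ has $|C|\le\phi|D|$ and has all its pairs at distance greater than $hs$ in $G-C_{hs}$. A graph with no such cut is an *$(h,s)$-length $\phi$-expander*. A cut $C$ is an *$(h,s)$-length $\phi$-expander decomposition* with cut slack $|C|/(\phi|A|)$ if $G-C_{hs}$ is such an expander.

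**Lemma 2.3.** *Suppose every $A$-respecting $h$-length demand can be routed along paths of length at most $hs/2$ with load at most $U/(3\phi)$. Then $G$ is an $(h,s)$-length $\phi$-expander.*

*Proof.* If $C$ separates $D$ as in Definition 2.2, then every routing path $P$ has $C(P)>1/2$. Hence $|D|/2<|C|/(3\phi)$, and so $|C|>\phi|D|$. ∎

The lower bound mentioned above is standard. Take a $d$-regular graph with unit lengths and capacities, girth above $2s+1$ and $d=n^{\Omega(1/s)}$. Let $h=2$ and $\phi=1/d$. Any edge that still has length at most $2$ is a sparse cut by itself. So a decomposition has $C(e)>1/(2s)$ on every edge, and its cut slack is at least $d/(4s)$.

### 2.3 A Covering Theorem

Both of our results follow from the statement below, which we prove in Sections 3–5.

**Theorem 2.4 (Covering Theorem).** *Let $G$ be an $n$-node directed graph with in- and out-degrees at most $2$, lengths $\ell$ and capacities $u$. Let $h>0$, let $2\le k\le\log^{1/4}n$ be an integer, and let $b=n^{1/k}$. In time $n^{1+o(1)}b^{O(1)}$ one can compute a length increase $w\ge0$ and a family of pairs $Y\subseteq W\subseteq V$, called hubs, such that w.h.p.*
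$$|w|:=\sum_eu_ew_e\le b^{O(1)}nh,\qquad \sum_{\text{hubs}}|W|\le b^{O(1)}n,$$
*and the following hold under the lengths $\ell+w$.*

1. *The nodes of each closed walk of length at most $h$ lie in $Y$ for some hub.*
2. *For each hub and $v,v'\in Y$ there is a unit flow from $v$ to $v'$ in $G[W]$ that uses paths of length $O(k\log k)h$ and avoids edges of capacity below $1$. If each pair of a unit demand is routed by this flow, for any hub containing the pair, then the load is at most $u$.*

**Parameters.** We may assume that $n$ exceeds a large constant. Let $K=\Theta(k\log k)$ be an integer with a large hidden constant, and set
$$\beta=n^{1/k^2},\quad R=Kh,\quad\delta=\frac1{1000K},\quad I=k+2,\quad\eta_i=\beta^{10(i-I)-2},\quad\pi_i=nb^{1-i}.$$
The bound on $k$ gives $(\log n)^{O(K)}\le\beta$ and $\delta^{-3}\le\log n$. Also $\beta^{O(k)}=b^{O(1)}$.

**Preprocessing.** Scale lengths so that $h=n^4$, round each length up to a positive integer, and double $h$. A closed walk can be shortened to $n^2$ edges without changing its node set, so rounding loses no relevant walk. Treat capacities above $n$ as infinite. This is harmless because we will route unit demands along simple paths. Set $w_e=h$ on edges with $u_e<b/\eta_1$, at total cost $b^{O(1)}nh$. Finally, delete all edges that are now longer than $h$.

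From now on $w$ only increases, and "length" means the current value of $\ell+w$. A *short cycle* is a closed walk of length at most $h$.

### 2.4 Flow Requests

A *request* consists of:

- a graph $G[W]$ or its reverse, and a *unit weight* in $[1/n,b]$;
- *sources*, each with an integer supply and an integer *budget* of at most $31R$;
- *sinks*, each with a positive integer capacity and an integer *offset*, which is $0$ unless stated otherwise.

A *link* serves one unit of supply by a path from its source to a sink, of length at most the budget minus the offset. Requests are partitioned into *groups*, each with a *tolerance*. A group *fails* if its unserved supply has weight greater than its tolerance. The *loss* is the total weight of unserved supply in failed groups.

**Lemma 2.5 (Serving Requests).** *Given requests and $\eta\in[\eta_1,1]$, one can compute links, an integral length increase $p$, and a set of full sinks in each request of a failed group. If the loss is $\mu$, then:*

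- *(a) the links have total weighted load $O(\log^2n)\eta u$, and each sink receives $O(\log n)$ times its capacity;*
- *(b) $|p|\le\beta h\mu/\eta$;*
- *(c) after $p$ is added to the lengths, in each request of a failed group, the distance from any source with unserved supply to any non-full sink is at least the budget minus the offset;*
- *(d) the full sinks of a request have total capacity at most its supply, and all full sinks together have weighted capacity at most $\mu$.*

*The time is $n^{o(1)}$ times the total size of the requests, counting supplies in unary.*

Calling this lemma does not change $w$. We decide afterwards whether to add $p$. The proof is in Appendix A.

## 3 Blocks and Carving

This section describes how we divide up responsibility for short cycles.

**Definition 3.1 (Block).** A *block* is a pair of node sets $Q\subseteq W$. It is responsible for the short cycles inside $Q$. Its *size* is $N=|W|$ and its *weight* is $\omega=N^{1/k}$. With $d_W$ denoting distance in $G[W]$, its *potential* is
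$$\omega|Q|+\frac{\omega}{N}\bigl|\{(v,v')\in W^2:d_W(v,v')\le24R\}\bigr|\ \le\ 2\omega N .$$

**Definition 3.2 (Carving).** Let $S\subseteq W'\subseteq Q$, and suppose $W'$ contains every short cycle inside $Q$ that meets $S$. *Carving* $(S,W')$ removes $S$ from $Q$ and creates the block $(W',W')$. It is *legal* if $|W'|^{1+1/k}\le\omega|S|/4$.

A legal carve keeps every short cycle accounted for. It lowers the total potential by at least $\omega|S|/2\ge|W'|$. Increasing lengths never raises the potential.

**Lemma 3.3 (Peeling Lemma).** *Given a block, one can w.h.p. perform legal carves and then find at most $\beta$ sets $Y\subseteq Q$, called seeds, such that:*

- *every short cycle inside $Q$ lies in a seed;*
- *each seed has $|Y|\ge N/\beta$ and $d_W(v,v')\le24R$ for all $v,v'\in Y$.*

*The time is $b^{O(1)}$ times the total size of the block and the blocks created.*

*Proof.* Let $Q_0$ be the initial $Q$. Let $\bar d(v,v')=\max\{d_W(v,v'),d_W(v',v)\}$, and let $B(v,r)$ be the $\bar d$-ball in $Q_0$. Sample $\Sigma\subseteq Q_0$ at rate $\min\{1,\Theta(\beta\log n/N)\}$, and compute distances to and from each sampled node.

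Choose a maximal set of *centers* $z\in\Sigma$ whose balls $B(z,4R)$ are disjoint and have size at least $N/\beta$. There are at most $\beta$ centers. Let $\lambda(v)$ be the $\bar d$-distance from $v$ to the nearest center, or $\infty$ if there is none. A ball $B(v,2R)$ of size at least $N/\beta$ contains a sampled node $z$ w.h.p. Then $B(z,4R)$ is large, so it meets the ball of a center. Hence
$$\lambda(v)>10R\ \Longrightarrow\ |B(v,2R)|<N/\beta. \tag{1}$$

While some $v\in Q$ has $\lambda(v)>11R$, we carve as follows. Let $F_j$ consist of the nodes $x\in Q$ such that

- $\lambda(x)>11R-jh$, and
- $d_W(x,z)\le R+jh$ for all $z\in\Sigma$ with $d_W(v,z)\le R$.

Let $S_0=\{v\}$. Let $S_{j+1}$ consist of the nodes reachable from $S_j$ by a path of length at most $h$ inside $F_{j+1}$. A short cycle inside $Q$ that meets $S_j\subseteq F_j$ lies in $F_{j+1}$, and hence in $S_{j+1}$. We carve $(S_j,S_{j+1})$ for the first $j$ at which this is legal.

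We claim that such a $j<K$ exists. For $x\in S_K$, the sample misses the set
$$\{z\in Q_0:d_W(v,z)\le R,\ d_W(x,z)>2R\}.$$
By a union bound over $(v,x)$, w.h.p. this set has fewer than $N/\beta$ nodes. Every $z\in S_K$ has $d_W(v,z)\le R$. So fewer than $2|S_K|N/\beta$ ordered pairs of $S_K$ have $\bar d>2R$, and some $x\in S_K$ has $|B(x,2R)|>|S_K|-2N/\beta$. By (1), $|S_K|<3N/\beta$.

Put $a_j=\log_2(N/|S_j|)\ge\log_2(\beta/3)\ge4k$. If carving is illegal at $j$, then
$$a_j>(1+1/k)a_{j+1}-2\ge(1+\tfrac1{2k})a_{j+1}.$$
This cannot happen $K$ times, because $a_0\le k^2\log_2\beta$. This proves the claim. Testing membership in $F_j$ takes time $O(|\Sigma|)$, so truncated Dijkstra searches find the carve in time $b^{O(1)}|S_{j+1}|$.

At the end, the seeds are the sets $B(z,12R)\cap Q$ for the centers $z$. All remaining nodes have $\lambda\le11R$, so the seeds contain all remaining short cycles. Only nodes with $\lambda>10R$ were removed, so each seed contains $B(z,4R)$. ∎

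## 4 Certifying Expansion by Random Growth

We now describe a random experiment on the seeds, called a *trial*. We prove three facts about it: its expected load is small, a large loss lets us lower the potential, and a typically small loss certifies a routing.

### 4.1 Trials

A trial acts on all seeds of all blocks in lockstep. It makes one call to Lemma 2.5 per step, with a fixed $\eta$. Consider a seed $Y$ of a block $(W,Q)$, and let $y=|Y|$. Set $x_0=1$. While $y/x_j>\beta^{10k}$, set
$$g_j=\lceil(y/x_j)^{1/(4k)}\rceil,\qquad x_{j+1}=g_jx_j.$$
Each step multiplies $\log(y/x_j)$ by at most $1-1/(4k)$, so this stops at some $x_J\le y$ with $J\le K$.

Initially each node of $Y$ is a *root* and is the only leaf of its *out-tree* and its *in-tree*. Tree edges will be links in $G[W]$, directed away from the root in out-trees and toward it in in-trees. Each leaf sits at a node of $Y$. Let $t=\lceil\log^2n\rceil$ and $\nu_j=(\log n)^{3j}$.

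**Growth step $j<J$.** Write $g=g_j$. Color the roots $t$ times, independently and uniformly, with $g$ colors. This gives $tg$ *classes*. For each class and direction, make a request of unit weight $\omega/(tg)$:

- the sources are the leaves of the trees in that class, each with supply $g$ and budget $3h$;
- the sinks are the nodes of $Y$, each with capacity $\lceil8\delta^{-3}\rceil\nu_j$.

The requests of one seed and direction form a group with tolerance $\delta\omega y$. If either group fails, *abandon* the seed. Otherwise choose a uniformly random class and discard all other roots. The links of that class create the new leaves.

After $j$ steps each tree has at most $x_j$ leaves, counting only those at depth $j$. By Lemma 2.5(a), at most $\nu_j\le\sqrt\beta$ leaves of each direction sit at any node. By Chernoff bounds, the number $c_j$ of roots satisfies $y/2\le c_jx_j\le2y$ w.h.p. In the negligible event that it does not, we also abandon the seed.

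**Last step.** Call a root *large* if both its trees have at least $x_J/2$ leaves. For each large root and direction, make a request of unit weight $\omega/c_J$, oriented so that its links extend the tree:

- the sources are the nodes of $Y$, each with supply $1$ and budget $25R$;
- the sinks are the leaves of the tree, each with capacity $\lceil4y/x_J\rceil$.

These requests have tolerance $0$. Finally, choose a uniformly random root.

A *port* is a node of $Y$ together with a direction, and it has weight $\omega$. The trial gives each port a walk of length at most $28R$ from or to the chosen root. If the seed was abandoned, the root is not large, or the port was not served, it gives $\bot$ instead.

The *loss* of the trial is the sum of the losses of its calls. The *expected load* of the ports on an edge is the sum, over ports, of the weight times the expected number of traversals. Since $c_J\le2b^{10}$, a trial takes $n^{o(1)}b^{O(1)}$ time per node of each block.

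### 4.2 Load Lemma

**Lemma 4.1 (Load Lemma).** *The ports have expected load at most $\beta\eta u/2$.*

*Proof.* Condition on everything up to the computation of a link in growth step $j$.

- Its class is chosen with probability at most $1/(tg_j)$.
- Its root then survives the remaining growth steps with probability at most $x_{j+1}/x_J$.
- That root is finally chosen with probability at most $2x_J/y$.

The link has at most $x_J/x_{j+1}$ final leaves below it, and each serves $O(\log n)y/x_J$ ports. Multiplying, the link is used $O(\log n)/(tg_j)$ times in expectation. Its contribution is therefore $O(\log n)$ times its unit weight. A link of the last step contributes exactly its unit weight. By Lemma 2.5(a), the total is $O(K\log^3n)\eta u$. ∎

### 4.3 Progress Lemma

**Lemma 4.2 (Progress Lemma).** *W.h.p., given a trial of loss $\mu$, we can add a length increase of size at most $\beta h\mu/\eta$ and perform legal carves so that the total potential drops by at least $\mu/\beta^4$.*

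*Proof.* Add the increases $p$ from all calls. Their size is bounded by Lemma 2.5(b). We treat the two kinds of step separately, using the two terms of the potential.

*Loss in the last step.* In each block, take the seed and direction with the largest loss. This is at least a $1/(2\beta)$ fraction of the block's loss in this step. By Lemma 2.5(d), each of the requests has at most $x_J/4$ full leaves, so it has at least $x_J/4$ others.

Suppose a node is unserved for $r$ roots. It contributes $r\omega/c_J$ to the loss. By Lemma 2.5(c), it is now at distance at least $25R$, in the relevant direction, from at least $rx_J/(4\nu_J)$ nodes of $Y$. All of them were within $24R$ before. The drop in potential is thus at least
$$\frac{c_Jx_J}{4\nu_JN}\ge\frac1{8\beta^{3/2}}$$
times the loss of this seed and direction.

*Loss in growth steps.* The total such loss in a block is at most $4\beta\omega N$. It therefore suffices to find, in each block with a failed group, carves that lower the potential by $\omega N/(4\beta^2)$. Fix a failed group, say for out-trees in step $j$, and write $g=g_j$.

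We first record a property of the colorings. W.h.p., any $g$ roots have fewer than $\delta gt/4$ incidences with any set of at most $\delta^2gt$ classes. Indeed, the number of incidences is a sum of independent indicators with mean at most $\delta^2gt$. It reaches $\delta gt/4$ with probability at most $(4e\delta)^{\delta gt/4}\le2^{-1.5\delta gt}$. There are at most $n^g2^{\delta gt/2}$ choices of roots and classes, and $\delta t\ge\log^{1.5}n$.

Call a leaf *stuck* if it has unserved supply in at least $\delta t/4$ classes. There are at most $2y$ leaves and more than $\delta tgy$ unserved units. Hence at least $\delta y/2$ leaves are stuck.

Call $v\in Y$ *crowded* if stuck leaves of at least $g$ different roots reach $v$ within distance $2h$. By Lemma 2.5(c), a crowded node is full in every class in which one of these leaves has unserved supply. By the coloring property, that is more than $\delta^2gt$ classes. The total supply is at most $2tgy$, so Lemma 2.5(d) allows at most $\delta y/(4\nu_j)$ crowded nodes.

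It follows that at least $\delta y/4$ stuck leaves sit at uncrowded nodes. They occupy at least $\delta y/(4\nu_j)\ge N/\beta^2$ distinct nodes. Assign each such node to the root of one stuck leaf that sits there. Let $S_z$ be the set assigned to root $z$, so that $|S_z|\le x_j$.

Let $W_z$ consist of the nodes $v\in Q$ such that fewer than $g$ roots have a stuck leaf reaching $v$ within distance $h$, and $z$ is one of these roots. Then $\sum_z|W_z|\le gN$. Dijkstra's algorithm with $g$ labels per node finds the crowded nodes and the sets $W_z$ in time $\tilde O(gN)$.

Suppose a short cycle inside $Q$ passes through $x\in S_z$ and through $v$. Then $x$ reaches $v$ within $h$, and any leaf that reaches $v$ within $h$ reaches $x$ within $2h$. Since $x$ is uncrowded, $v\in W_z$.

Discard the roots with $|W_z|>2\beta^2g|S_z|$. The remaining sets $S_z$ still have total size at least $N/(2\beta^2)$. Since $y/x_j>\beta^{10k}$, each remaining root satisfies
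$$|W_z|^{1+1/k}\le(2\beta^2g)^2|S_z|x_j^{1/k}\le16\beta^4(y/x_j)^{1/(2k)}|S_z|x_j^{1/k}\le\omega|S_z|/4 .$$
So we may legally carve the pairs $(S_z,W_z\cap Q)$ one after another. The potential drops by at least $\omega N/(4\beta^2)$. ∎

### 4.4 Success Lemma

**Lemma 4.3 (Success Lemma).** *Suppose the loss of a trial exceeds $\pi$ with probability at most $1/100$. Then the ports that receive $\bot$ with probability greater than $1/10$ have total weight at most $\beta\pi$.*

*Proof.* Fix a seed and a direction. Let $\Delta_j$ be $c_jx_j$ minus the number of leaves, or $0$ once the seed is abandoned. A group that does not fail has at most $\delta tg_jy$ unserved units. Averaging over the choice of class gives $\mathbb E[\Delta_{j+1}]\le\mathbb E[\Delta_j]+\delta y$, so $\mathbb E[\Delta_J]\le y/1000$. At most a $4\Delta_J/y$ fraction of the trees have fewer than $x_J/2$ leaves. Summing over both directions, a root that is not large is chosen with probability at most $1/100$.

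Apart from this event, a loss above $\pi$ and a negligible event, a port can receive $\bot$ only as follows: the loss is at most $\pi$, and either a group of its seed failed or it was unserved for the chosen root. A failed group in a growth step has loss above $\delta\omega y$, while the ports of its seed have weight $2\omega y$. So the expected weight of these ports is at most $2\pi/\delta+\pi$. By Markov's inequality, the ports for which this happens with probability above $7/100$ have weight $O(\pi/\delta)\le\beta\pi$. ∎

## 5 Computing Length-Constrained Expander Decompositions

The algorithm starts with the single block $(V,V)$ and runs $I$ epochs. Each epoch turns its blocks into hubs and repairs the hubs of earlier epochs.

### 5.1 Hubs and Epochs

A hub $Y\subseteq W$ inherits the size $N$ and weight $\omega$ of the block it came from. It has a procedure that samples a root and, for each port $v$, a walk $P_v$ in $G[W]$ from or to the root, or $\bot$. Each port also has a *promise* $r(v)$. Define
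$$T_i=28R+2ih,\qquad n_j=N\beta^{-(1+1/k)^j},\qquad \theta_i=\frac1{10}+\frac{i-1}{10I}.$$
Our choice of $K$ ensures $n_K\le1/n$ and $T_{I+1}\le29R$. The following invariants hold at the start of epoch $i$.

- **(H1)** Every short cycle lies in the set $Q$ of a block or the set $Y$ of a hub.
- **(H2)** The ports of all hubs have expected load at most $\beta\eta_{i-1}u$.
- **(H3)** For each hub, direction and $0\le j\le K$, at most $3^in_j$ ports have $r(v)>T_i+jh$.
- **(H4)** The ports with $\Pr[P_v=\bot\text{ or }P_v\text{ is longer than }r(v)]>\theta_i$ have total weight at most $2\beta\pi_{i-1}$.

During an epoch, ports may be marked *damaged* or *retired*. Marks last until the epoch ends. An *anchor* is an unmarked port that belonged to the hub at the start of the epoch. The *level* of an out-port is
$$\mathrm{lev}(v)=\min\{r(a)+d_W(a,v):a\text{ is an out-anchor of the same hub}\},$$
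and the level of an in-port is defined symmetrically. Levels never decrease during an epoch, and each anchor has $\mathrm{lev}(a)\le r(a)$.

Epoch $i$ uses $\eta=\eta_i$ and repeats the following *round*.

1. **Inspect.** For each port that a surviving hub had at the start of the epoch, estimate $\Pr[P_v=\bot\text{ or }P_v\text{ is longer than }r(v)+h]$. Use $O(I^2\log n)$ samples, so that the error is at most $1/(40I)$. Mark the port damaged if the estimate exceeds $\theta_i+1/(20I)$.

2. **Trim.** For each hub and each direction in turn, let $Y_j=\{v\in Y:\mathrm{lev}(v)>T_i+jh\}$. Take the least $j\in\{0,\dots,K\}$ with $|Y_j|>2\cdot3^in_j$, if there is one. If $j=0$, replace the hub by the block $(Y,Y)$. Otherwise create the block $(Y_{j-1},Y_{j-1})$ and remove $Y_j$ from $Y$.

3. **Peel.** Apply Lemma 3.3 to every block, including those it creates.

4. **Repair.** For each hub and direction, make a request with unit weight $\omega$ and tolerance $0$. The sources are the damaged ports still in $Y$, with supply $1$ and budget $\mathrm{lev}(v)+h$. The sinks are the anchors, with capacity $1$ and offset $r(a)$. Links are oriented to extend the anchors' walks. If the total loss exceeds $\pi_i$, add $p$ to $w$, retire the full anchors, and start a new round.

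5. **Test.** Run $t$ independent trials. If one has loss above $\pi_i$, apply Lemma 4.2 to it and start a new round. Otherwise end the epoch.

After trimming, $|Y_j|\le2\cdot3^in_j$ for all $j$. In particular $Y_K$ is empty, so all budgets in step 4 are at most $31R$.

When the epoch ends, each seed becomes a hub with all promises equal to $28R$, and the blocks are discarded. To sample the new hubs, we run a fresh trial on a stored copy of the current lengths and seeds. The ports remaining in old hubs are updated as follows.

- An undamaged port keeps its walk, and its promise grows by $h$.
- A damaged port with a link uses its anchor's walk extended by the link. Its promise is $\mathrm{lev}(v)+2h$.
- Any other port gets $\bot$ and the promise $28R$.

### 5.2 Analysis of an Epoch

**Lemma 5.1.** *W.h.p. the invariants are preserved.*

*Proof.* (H1) Levels differ by at most $h$ along a short cycle inside $Y$. So such a cycle that meets $Y_j$ lies in $Y_{j-1}$, and trimming is safe. Carving is safe by definition. The final seeds cover the blocks by Lemma 3.3.

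(H2) Each anchor receives $O(\log n)$ links. By Lemmas 2.5(a) and 4.1, the new expected load is at most
$$\bigl(O(\log n)\beta\eta_{i-1}+O(\log^2n)\eta_i+\beta\eta_i/2\bigr)u\le\beta\eta_iu .$$

(H3) Consider the ports whose new promise exceeds $T_{i+1}+jh$. At most $3^in_j$ of them are undamaged, by the old (H3). The others lie in $Y_j$, so there are at most $2\cdot3^in_j$ of them.

(H4) Lengths have not changed since the last inspection. So an undamaged port violates its new promise with probability at most $\theta_i+3/(40I)\le\theta_{i+1}$. The same holds for a linked port, because a link to $a$ has length at most $\mathrm{lev}(v)+h-r(a)$. The unlinked damaged ports have weight at most $\pi_i$. Finally, all $t$ trials had loss at most $\pi_i$. So w.h.p. Lemma 4.3 applies, and the exceptional ports of the new hubs have weight at most $\beta\pi_i$. ∎

The next lemma shows that repairs do not set off a long chain reaction. Call a loss *paid* if it causes a new round.

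**Lemma 5.2.** *W.h.p. the paid losses of epoch $i$ total at most $4\beta^8\pi_{i-1}$, and its blocks have total size $b^{O(1)}n$.*

*Proof.* Epoch $1$ has no hubs and starts with potential at most $2\pi_0$. The loss bound follows from Lemma 4.2. The size bound holds because each carve lowers the potential by at least the size of the new block.

Now let $i>1$, so the epoch starts with no blocks. Fix any moment in the epoch, and let $X$ be the weight of the ports marked damaged so far.

If a port is unserved in a paid repair, its level rises by at least $h$. This follows from Lemma 2.5(c), because the full anchors are retired. A port is a source only while its level is at most $30R$. Hence paid repairs have total loss at most $31KX$. By Lemma 2.5(d), the retired ports also have weight at most $31KX$.

Consider a trim at index $j$. By (H3), at most $3^in_j$ ports of $Y_j$ are anchors, so more than $3^in_j$ are marked. These ports leave the hub, so they are charged only once. If $j=0$, the new block has potential at most $2\omega N=2\beta\omega n_0$. If $j\ge1$, it has potential at most
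$$2(2\cdot3^in_{j-1})^{1+1/k}\le8\cdot9^i\omega n_j .$$
In both cases this is at most $2\beta$ times the weight of the charged ports. So trimming creates potential at most $\beta^2X$ in total.

By Lemma 4.2, paid trials have total loss at most $\beta^6X$. All paid losses therefore sum to at most $\beta^7X$, and the length increase $w'$ added so far in this epoch has
$$|w'|\le\beta^8hX/\eta_i .$$

Take a damaged port that was not an exception in (H4). With probability at least $1/(40I)$, its walk exists and has become longer by more than $h$. By (H2), such ports have total weight at most
$$40I\cdot\beta\eta_{i-1}|w'|/h\le40I\beta^{-1}X\le X/2 .$$
Thus $X\le2\beta\pi_{i-1}+X/2$, that is, $X\le4\beta\pi_{i-1}$. This gives the loss bound. The blocks have total size at most twice the potential created, which is $b^{O(1)}n$. ∎

### 5.3 Completing the Decomposition

*Proof of Theorem 2.4.* Each paid loss in epoch $i$ exceeds $\pi_i=\pi_{i-1}/b$. By Lemma 5.2, the epoch has $b^{O(1)}$ rounds and increases $|w|$ by at most $4\beta^9h\pi_{i-1}/\eta_i\le b^{O(1)}nh$.

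Each block yields at most $\beta$ hubs, so the hubs have total size $b^{O(1)}n$. To sample all hubs once, we rerun one stored trial per earlier epoch and evaluate its links, and the stored repair links, under the current lengths. Hence each round takes time $n^{1+o(1)}b^{O(1)}$.

After the last epoch there are no blocks, so (H1) gives property 1. Every port has weight at least $1$ and $2\beta\pi_I=2\beta/b<1$, so (H4) has no exceptions. By (H3), all promises are at most $30R$.

Now let $v,v'$ lie in a common hub. With probability at least $3/5$, both the walk from $v$ to the root and the walk from the root to $v'$ exist and have length at most $30R$. Condition on this event, concatenate the walks, and shortcut the result to a simple path. This defines the flow from $v$ to $v'$. A unit demand uses each port with coefficient at most $5/3$. By (H2), its load is at most $2\beta\eta_Iu\le u$. Edges of capacity below $1$ were deleted in preprocessing. ∎

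**Theorem 5.3 (Fast Decompositions).** *There is a constant $c$ such that the following holds. Let $G$ have $m$ edges, each directed or undirected, with arbitrary lengths and capacities. Let $A$ be a node-weighting, let $h,\phi>0$, let $2\le k\le\log^{1/4}m$ be an integer, and let $s\ge ck\log k$. In time $m^{1+o(1)+O(1/k)}$ one can compute w.h.p. an $(h,s)$-length $\phi$-expander decomposition with respect to $A$ with cut slack $m^{O(1/k)}$.*

*Proof.* Replace each undirected edge by a directed edge $a\to a'$ of the same length and capacity, with free edges from both endpoints to $a$ and from $a'$ to both endpoints. Let $\tau=|A|/m$. Replace each non-isolated vertex $v$ by a cycle of free edges, with one node per incident edge and $\lceil A(v)/\tau\rceil$ further nodes. The resulting graph has $\Theta(m)$ nodes and degrees at most $2$.

Apply Theorem 2.4 with length bound $2h$ and capacities $u=U/(3\phi\tau)$. Let $C=w/(hs)$, which vanishes on free edges. Then $|C|=3\phi\tau|w|/(hs)\le m^{O(1/k)}\phi|A|$.

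An $A$-respecting $h$-length demand in $G-C_{hs}$ spreads to $\tau$ times a unit demand on the new nodes. Each of its pairs lies on a closed walk of length at most $2h$. So it can be routed with load at most $U/(3\phi)$ along paths of length $O(k\log k)h\le hs/2$. Lemma 2.3 completes the proof. ∎

Theorem 1.1 follows by taking the largest admissible $k$ and using $m\le n^2$.

## 6 Directed Multi-Commodity Flow with Symmetric Demands

We now prove Theorem 1.2. Inside a hub, tree growth cannot fail. This lets us sample an unbiased estimate of the load of a routing, which is enough to run multiplicative weights.

Let pair $i$ have demand $d_i$, and write $m$ for $m+q$. Round the demands up to powers of two. Let $k=\Theta(1/\epsilon)$, $b=m^{1/k}$ and $\alpha=k^2\log k$. We give a test that w.h.p. accepts if congestion $1$ is feasible, and accepts only if congestion $O(\alpha)$ is feasible. Running it with the capacities $U$ scaled by $O(\log m)$ different powers of two proves the theorem.

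The test maintains lengths $\ell_e$, initially $1/U_e$, and the quantity $\Psi=\sum_eU_e\ell_e$. It runs in phases. Let $\ell^0$ and $\Psi^0$ be the values at the start of a phase.

### 6.1 Assigning Pairs to Hubs

Let $h_0=\Psi^0/\sum_id_i$. For each demand value $d$, and for $h=h_0,2h_0,4h_0,\dots$, let $\mathcal R_{d,h}$ be the set of pairs of demand $d$ that are still unassigned. Split each of them into $\lceil m/|\mathcal R_{d,h}|\rceil$ *pieces* of equal size $\tau$. Replace vertices by cycles of free edges, giving each piece a private node at each of its endpoints. This graph has $\Theta(m)$ nodes.

Apply Theorem 2.4 with lengths $\ell^0$, bound $h$ and capacities $u=\Gamma U/\tau$. Since $\tau\le d|\mathcal R_{d,h}|/m$, a suitable $\Gamma=b^{O(1)}$ ensures
$$\sum_eU_ew_e\le hd|\mathcal R_{d,h}|/20 .$$
Assign a pair to a hub if that hub's set $Y$ contains all nodes of its pieces. Reject if more than a suitable $O(\log m)$ values of $h$ are needed.

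**Lemma 6.1.** *If congestion $1$ is feasible, then this step does not reject, and $\sum_{d,h}hd|\mathcal R_{d,h}|=O(\Psi^0)$.*

*Proof.* Fix a feasible flow. Let $L_i$ be the average $\ell^0$-length of the round trips of pair $i$, so that $\sum_id_iL_i\le\Psi^0$. If the pair stays unassigned at $h$, then all its round trips have $(\ell^0+w)$-length above $h$. By the bound on $w$, at most a tenth of the pairs in $\mathcal R_{d,h}$ have average $w$-length above $h/2$. Hence
$$|\mathcal R_{d,2h}|\le|\{i:d_i=d,\ L_i>h/2\}|+|\mathcal R_{d,h}|/10 .$$
The first term vanishes after $O(\log m)$ doublings, which gives the first claim. Multiplying by $2hd$ and summing gives
$$\tfrac45\sum_{d,h}hd|\mathcal R_{d,h}|\le h_0\sum_id_i+8\sum_id_iL_i\le9\Psi^0. \qquad∎$$

### 6.2 Sampling the Load

Divide the pieces assigned to each hub into $O(\log m)$ *teams* whose sizes are powers of two. We process the teams one at a time.

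For a team with $y$ nodes, write $y$ as a product of at most $k+1$ powers of two, each $O(b)$. Start with every team node as a root. For each factor $g$, keep a uniformly random $1/g$ fraction of the roots. Then, in each direction, compute an integral flow in $G[W]$ between the surviving leaves, $g$ units each, and the team nodes, one unit each. Its paths create the new leaves.

This flow uses only edges with $u_e\ge1$, with capacities $\lceil gu_e\rceil$. It has at most twice the minimum cost under the current $\ell$, where the factor $2$ allows for rounding lengths in Theorem 2.1. Let $f$ be $\tau$ times this flow. After computing it, update
$$\ell_e\leftarrow\ell_e(1+\sigma f_e/U_e),$$
where $\sigma$ is fixed below.

Each of these flow problems is feasible. Indeed, any assignment of $g$ team nodes to each leaf is a sum of $g$ unit demands, so Theorem 2.4 gives a fractional solution. Let $f^*$ be $\tau$ times that solution. Teams from one call to Theorem 2.4 are node-disjoint. So for some $\Gamma'=b^{O(1)}$, the flows $f^*$ of an entire phase sum to at most $\Gamma'U$, and so do the flows $f$ of any one team. We set $\sigma=1/(4\Gamma')$.

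**Lemma 6.2.** *Conditioned on everything before a team is processed, the expected sum of its flows $f$ is the load of a routing of its pieces.*

*Proof.* At the end there is one root, and both its trees have all $y$ team nodes as leaves. Route each piece through this root in both directions, and average over the outcomes. A link created when trees reach $x$ leaves belongs to the final root with probability $x/y$. It is then used exactly $y/x$ times. So each link is used once in expectation. ∎

### 6.3 Completing the Approximation

Suppose congestion $1$ is feasible. Each of the $O(k)$ flows of a team has a comparison flow $f^*$ whose paths have $\ell^0$-length $O(k\log k)h$. By Lemma 6.1, the flows $f^*$ of a phase have total $\ell^0$-cost $O(\alpha)\Psi^0$. Lengths only grow, so throughout the phase
$$\Psi-\Psi^0\le2\sigma\sum\langle f^*,\ell\rangle\le2\sigma\bigl(O(\alpha)\Psi^0+\Gamma'(\Psi-\Psi^0)\bigr).$$
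Hence $\Psi\le(1+c'\sigma\alpha)\Psi^0$ for a constant $c'$. The test rejects if this inequality fails after some team. It accepts after $T=\lceil\log m/(\sigma\alpha)\rceil$ phases. So it accepts feasible instances w.h.p., and all lengths stay polynomially bounded.

Conversely, suppose it accepts. Then $\Psi\le m^{O(1)}$. Each update multiplies $U_e\ell_e$ by at least $2^{\sigma f_e/U_e}$. So the flows $f$ sum to at most $O(\log m/\sigma)U=O(\alpha T)U$.

For adapted random variables $X_j\in[0,B]$, the inequality $e^{-x}\le1-x/2$ on $[0,1]$ shows that $\exp\bigl(\sum_j(\tfrac12\mathbb E[X_j\mid\text{past}]-X_j)/B\bigr)$ is a supermartingale. Thus w.h.p.
$$\sum_j\mathbb E[X_j\mid\text{past}]\le2\sum_jX_j+O(B\log m).$$
Apply this to the teams' loads on each edge, with $B=\Gamma'U_e$. By Lemma 6.2, there are $T$ routings of the whole demand with total load $O(\alpha T)U$. Their average has congestion $O(\alpha)$.

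There are $b^{O(1)}$ phases, each taking time $m^{1+o(1)}b^{O(1)}$. This proves Theorem 1.2. ∎

## Appendix A: Serving Requests via Min-Cost Flows

*Proof of Lemma 2.5.* We make several *passes*. A pass starts with $p=0$ and fresh sink capacities. It processes, one at a time, the requests of those groups whose unserved weight still exceeds their tolerance.

For a request of unit weight $\omega$, give each edge capacity $\lfloor\eta u_e/\omega\rfloor$. By preprocessing, this is at least $\eta u_e/(2\omega)$. The *profit* of a path is the budget of its source, minus the offset of its sink, minus its length under $\ell+w+p$. By Theorem 2.1, compute an integral flow $f$ of maximum total profit on the remaining supply, together with optimal dual edge variables $\gamma_e$.

The flow is acyclic because lengths are positive. All its paths have nonnegative profit, so they are links. On each edge of finite capacity, update
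$$p_e\leftarrow p_e+\gamma_e+\bigl\lceil(p_e+1)\,\omega f_e/(\eta u_e)\bigr\rceil .$$

By complementary slackness, after this update no path from a source with unserved supply to an unsaturated sink has positive profit. Later updates preserve this.

Suppose $f$ has value $F\ge1$. Duality gives $\eta\sum_eu_e\gamma_e\le62R\omega F$. The last term of the update adds at most
$$\omega\sum_ef_e(p_e+1)+2n^2\le32R\omega F$$
to $\eta|p|$. If $F=0$, nothing changes. So at the end of the pass, $\eta|p|$ is at most $94R\le\beta h$ times the weight served in the pass.

Each request multiplies $p_e+1$ by at least $2^{\omega f_e/(\eta u_e)}$, where the exponent is at most $1$. An edge with $p_e>31R$ is never used. Hence one pass has weighted load $O(\log n)\eta u$.

After each pass, let $\mu$ be the current loss. If $\mu=0$, stop and return $p=0$. If the weight served in the pass is at most $\mu$, stop, return its $p$, and declare the sinks it saturated in failed groups to be full. Properties (b), (c) and (d) follow. Otherwise the loss has at least halved, and we make another pass. There are therefore $O(\log n)$ passes, which gives (a) and the running time. ∎
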